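\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{fullpage,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand\R{\mathbb{R}}
\newcommand\F{\mathbb{F}}
\newcommand\G{\mathcal{G}}
\newcommand\HH{\mathcal{H}}
\newcommand\NN{\mathcal{N}}
\newcommand\Gu{{\mathcal{G}^{(0)}}}
\newcommand\Gxx{\mathcal{G}^x_x}
\newcommand\fA{\mathfrak{A}}
\newcommand\fg{\mathfrak{g}}
\newcommand\fh{\mathfrak{h}}
\newcommand\fk{\mathfrak{k}}
\newcommand\fl{\mathfrak{l}}
\newcommand\fn{\mathfrak{n}}
\newcommand\fs{\mathfrak{s}}
\newcommand\an{\mathsf{a}}
\newcommand\eps{\varepsilon}
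\newcommand\ev{\mathrm{ev}}
\DeclareMathOperator\Ind{Ind}
\DeclareMathOperator\Prim{Prim}
\DeclareMathOperator\Prob{Prob}
\DeclareMathOperator\Stab{Stab}
\DeclareMathOperator\Sub{Sub}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Lie{Lie}
\DeclareMathOperator\Gr{Gr}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\SL{SL}

\begin{document}

\title{The primitive spectrum of C$^*$-algebras of Lie groupoids and Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a Hausdorff Lie groupoid $\G$, we determine when a primitive ideal of $C^*(\G)$ induced from an isotropy group lies in the closure of a given set of induced primitive ideals, assuming only that the group of connected components of this isotropy group is amenable. Neither $\G$ nor its isotropy has to be amenable, and the representations need not be tempered. We obtain a description of the topological space $\Prim C^*(\G)$ whenever $C^*(\G)$ is nuclear. We prove a parallel result for actions of Lie groups and $p$-adic algebraic groups on separable C$^*$-algebras. It gives, in terms of Mackey's parameters, the topology on the primitive spectrum of every connected Lie group and of every linear algebraic group over a local field of characteristic zero. For groupoids that are not smooth the description fails already in the type~I case.
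\end{abstract}

\maketitle

\section*{Introduction}

The ideals of a C$^*$-algebra correspond to the open subsets of its primitive spectrum. To understand them one therefore needs both a list of the primitive ideals and the Jacobson topology on this list. For group algebras, crossed products and groupoid algebras the list is supplied by Mackey's theory~\cite{Mac}, but much less is known about the topology. The aim of this paper is to determine it for Lie groupoids and Lie groups.

Let $\G$ be a second countable Hausdorff locally compact groupoid with a Haar system. Denote by $\Stab(\G)^\wedge$ the set of pairs $(x,\tau)$, where $x\in\Gu$ and $\tau$ is an irreducible unitary representation of the isotropy group $\Gxx$. Induction defines a map $\Ind\colon\Stab(\G)^\wedge\to\Prim C^*(\G)$. It is surjective when the orbits are locally closed. By the solution of the Effros--Hahn conjecture~\cite{EH,Sau,GR,Ren,IW1}, it is also surjective when $\G$, or just its orbit equivalence relation, is amenable.

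The study of the topology began with Glimm~\cite{Gli}, who treated continuously varying stabilizers, and Fell~\cite{Fel}, who topologized the set of pairs $(S,\rho)$ consisting of a closed subgroup and an irreducible representation of it. Fell showed that induction is continuous on this space. This gives the implication ``$\Leftarrow$'' in the following hypothetical description of the closure of a set $\Omega\subset\Stab(\G)^\wedge$, where $\prec$ denotes weak containment:
\begin{equation}\tag{$*$}\label{eq:star}
\Ind(x,\tau)\in\overline{\Ind\Omega}\quad\Longleftrightarrow\quad
\tau\prec\Ind_S^{\Gxx}\rho\ \ \text{for some}\ \ (S,\rho)\in\overline{\G\Omega}\ \ \text{with}\ \ S\subset\Gxx.
\end{equation}
Baggett~\cite{Bag} proved a criterion of this kind for semidirect products of abelian and compact groups and made conjectures about more general extensions. Later the topology was found for actions whose stabilizers lie in one abelian subgroup~\cite{Wil1}, for proper actions~\cite{EE} and for some groupoids with abelian isotropy~\cite{vWW}. For nilpotent and exponential Lie groups it is given by the orbit method~\cite{Bro,LL}.

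The closest results to ours are due to Christensen and Neshveyev. In~\cite{CN1} they described $\Prim C^*(\G)$ for all amenable \'etale groupoids with abelian isotropy, confirming in this case a conjecture of van Wyk and Williams. For abelian $\Gxx$ the weak containment in~\eqref{eq:star} means that $\tau|_S=\rho$, so \eqref{eq:star} is a form of their theorem. In~\cite{CN2} they allowed isotropy groups of local polynomial growth, with the sum over all limit pairs in place of a single pair. This covers all \'etale groupoids with type~I C$^*$-algebras.

In all these results the isotropy groups are amenable wherever they are allowed to jump. For type~I \'etale groupoids this is no restriction. For Lie groups it excludes basic examples of Mackey's theory, such as the Poincar\'e group and $\R^n\rtimes\SL_n(\R)$. Moreover, there is a real obstruction: \eqref{eq:star} fails for a groupoid with type~I C$^*$-algebra whose only nontrivial isotropy group is $\SL_2(\R)$, see Remark~\ref{rem:counter}.

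\smallskip

We show that this obstruction disappears in the smooth category. Our main result (Theorem~\ref{thm:Lie}) is that \emph{\eqref{eq:star} holds for every Lie groupoid at every point $x$ such that the component group of $\Gxx$ is amenable}. Nothing is assumed about the other isotropy groups or about the orbits. As a consequence, \eqref{eq:star} describes the entire primitive spectrum, hence all ideals, of every nuclear full C$^*$-algebra of a Lie groupoid (Corollary~\ref{cor:nuclear}).

The same method applies to actions of Lie groups and $p$-adic algebraic groups on arbitrary separable C$^*$-algebras, with smoothness replaced by a condition on the inducing subgroups (Theorem~\ref{thm:crossed}). This condition is automatic for the action of a connected Lie group on the dual of its nilradical, and of an algebraic group on the dual of its unipotent radical. We thus get the topology on the primitive spectrum of all such groups (Theorem~\ref{thm:dual}). As always in Mackey's theory, the answer is stated in terms of representations of the stabilizers and their limits. In particular, we do not compute the unitary duals of reductive groups.

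Let us indicate the idea of the proof. We blow up the unit space so that the isotropy groups extend to a continuous family of subgroups $S_w$. Constructions of this kind have been used by Mohsen~\cite{Moh}, Bradd, Higson and Yuncken~\cite{BHY} and Hume~\cite{Hum}. Using the techniques developed for the Effros--Hahn conjecture, we show that \eqref{eq:star} holds once $\Gxx$ acts on the fiber over $x$ amenably \emph{modulo} the groups $S_w$. To achieve this, we record the limits of all exterior powers of the anchor map of the Lie algebroid. The successive leading terms of the anchor are then $1$-cocycles. On a subalgebra fixing the limit point they are also equivariant, and an equivariant $1$-cocycle on a perfect Lie algebra is zero. Hence every connected semisimple subgroup fixing $w$ lies in $S_w$, and this gives the required amenability.

\smallskip

Section~\ref{sec:prelim} contains notation and standard facts on induced representations. In Section~\ref{sec:limits} we prove the closure criterion under the relative amenability assumption. We verify this assumption for Lie groupoids in Section~\ref{sec:Lie}, and for actions of Lie groups and algebraic groups in Section~\ref{sec:groups}.

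\section{Preliminaries}\label{sec:prelim}

Locally compact spaces, groups and groupoids, including the Lie ones, are assumed to be Hausdorff and second countable. C$^*$-algebras are separable, and representations are nondegenerate and act on separable Hilbert spaces. All crossed products are full. We write $\pi\prec\pi'$ if $\ker\pi'\subset\ker\pi$.

\subsection{Groupoid crossed products and induction}
Let $\G$ be a locally compact groupoid with a Haar system $(\lambda^x)_{x\in\Gu}$. Denote by $\lambda_x$ the measure on $\G_x=s^{-1}(x)$ obtained from $\lambda^x$ by inversion. Let $A$ be a $\G$-algebra, with fibers $A_x$ and action $\alpha$. The crossed product $A\rtimes\G$ is a completion of the space $C_c(\G;A)$ of continuous compactly supported sections $g\mapsto f(g)\in A_{r(g)}$, see~\cite{MW}. For $A=C_0(\Gu)$ it is $C^*(\G)$.

We treat groups as groupoids. Thus, if $S$ is a group with left Haar measure $\beta_S$ and modular function $\delta_S$, a covariant representation $\rho$ integrates to
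$$
\rho(f)=\int_S\rho(f(t))\rho(t)\delta_S(t)^{-1/2}\,d\beta_S(t).
$$

Let $S\subset\Gxx$ be a closed subgroup and $\rho$ a representation of $A_x\rtimes S$ on $\HH$. The representation $\Ind_S^\G\rho$ acts on the Borel functions $\eta\colon\G_x\to\HH$ such that
$$
\eta(ht)=\delta_S(t)^{1/2}\rho(t)^{-1}\eta(h)\quad(t\in S),\qquad
\|\eta\|^2:=\int c(h)\|\eta(h)\|^2\,d\lambda_x(h)<\infty.
$$
Here $c\ge0$ is any Borel function with $\int_Sc(ht)\,d\beta_S(t)=1$ for all $h$. The action is
\begin{equation}\label{eq:ind}
\big((\Ind_S^\G\rho)(f)\eta\big)(h)=\int\rho\big(\alpha_h^{-1}(f(g))\big)\eta(g^{-1}h)\,d\lambda^{r(h)}(g).
\end{equation}
We use the following standard facts, see~\cite{MW,IW2,Wil2}.
\begin{enumerate}
\item[(I1)] Induction preserves weak containment and can be done in stages. Conjugate pairs $(S,\rho)$ induce equivalent representations.
\item[(I2)] A representation of $A\rtimes\G$ defines a projection-valued measure on $\Gu$, and the projections of invariant Borel sets lie in its commutant. The functor $\Ind_{\Gxx}^\G$ is an equivalence from the category of representations of $A_x\rtimes\Gxx$ onto the category of representations whose measure is concentrated on the orbit $[x]$. (By the disintegration theorem, the latter are the representations of the crossed product by $\G\ltimes(\G_x/\Gxx)$, and this groupoid is equivalent to $\Gxx$.)
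\item[(I3)] If $K$ is a closed subgroup of a group $G$, then $\tau\mapsto\Ind_K^G(\tau\otimes\ev_{eK})$ comes from a Morita equivalence between $A\rtimes K$ and $(A\otimes C_0(G/K))\rtimes G$. In particular, it reflects weak containment.
\end{enumerate}

\subsection{Fell topology}
The set $\Sub(\G)$ of closed subgroups of $\G$, with the Fell topology, is a locally compact $\G$-space, proper over $\Gu$. The group bundle $\Sigma=\{(S,t):t\in S\}$ over $\Sub(\G)$ has a Haar system $(\beta_S)_S$, see \cite[Section~1]{Ren}. Define $\omega(h,S)>0$ by requiring $\beta_{hSh^{-1}}$ to be $\omega(h,S)$ times the image of $\beta_S$ under conjugation by $h$. Then
\begin{equation}\label{eq:omega}
\omega(ht,S)=\omega(h,S)\delta_S(t)^{-1}\quad(t\in S).
\end{equation}

A representation $\rho$ of $A_x\rtimes S$ can be viewed as a representation of $A\rtimes\Sigma$, which we also denote by $(S,\rho)$. All irreducible representations of $A\rtimes\Sigma$ have this form. We write $\Sub(\G,A)^\wedge$ for the spectrum of $A\rtimes\Sigma$ with the Jacobson topology. This is Fell's space of subgroup--representation pairs. The groupoid acts on it continuously by conjugation. On $\varphi\in C_c(\Sigma;A)$ the action is given by $(h\rho)(\varphi)=\rho(\varphi^h)$, where
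$$
\varphi^h(S,t)=\omega(h,S)\,\alpha_h^{-1}\big(\varphi(hSh^{-1},hth^{-1})\big).
$$

Induction from all subgroups is implemented by one Hilbert $A\rtimes\Sigma$-module $\mathcal E$, see~\cite{Ren} and \cite[Section~2]{vWW}. For an ideal $I\subset A\rtimes\G$, let $I^\Sigma$ be the closed span of $\langle\mathcal E,I\mathcal E\rangle$. Then
\begin{equation}\label{eq:ISigma}
(\Ind_S^\G\rho)(I)=0\quad\Longleftrightarrow\quad\rho(I^\Sigma)=0.
\end{equation}
This implies continuity of induction: if $(S,\rho)$ lies in the closure of a set of pairs, then $\Ind_S^\G\rho$ is weakly contained in the sum of the representations induced by these pairs.

\subsection{Mackey pairs}\label{ssec:Mackey}
Every representation $\pi$ of $A$ defines a projection-valued measure $E_\pi$ on the standard Borel space $\Prim A$, with values in the center of $\pi(A)''$. On the open set corresponding to an ideal $I$ its value is the support projection of $\pi(I)$, see~\cite{Gli} and \cite[Appendix~G]{Wil2}. We say that $\pi$ \emph{lies over} $P$ if $E_\pi$ is concentrated at $P$. For type~I algebras this means that $\pi$ is a multiple of the irreducible representation with kernel $P$. Since $\Prim A$ is second countable, $E_\pi$ is compatible with direct integrals. In particular, almost all components of a representation lying over $P$ lie over~$P$.

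Each $P\in\Prim A$ belongs to $\Prim A_x$ for a unique $x$. Let $\G_P\subset\Gxx$ be its stabilizer. A \emph{Mackey pair} $(P,\tau)$ consists of $P$ and an irreducible representation $\tau$ of $A_x\rtimes\G_P$ whose restriction to $A_x$ lies over $P$. Then $\Ind_{\G_P}^\G\tau$ is irreducible, by~\cite{EW} and (I2). For $A=C_0(\Gu)$ the Mackey pairs are the points of $\Stab(\G)^\wedge$.

\subsection{Representations over $G$-spaces}\label{ssec:over}
Let $G$ be a locally compact group acting on $A$ and on a standard Borel space $Z$. By a \emph{family of subgroups} we mean an equivariant Borel map $Z\to\Sub(G)$. The stabilizers $G_z$ form such a family, and so does the intersection of two families.

A \emph{representation over $Z$} is a covariant representation $\sigma$ of $(A,G)$ together with an equivariant projection-valued measure on $Z$ commuting with $\sigma(A)$. We call it irreducible if only scalars commute with all these data. It can be realized on $\HH=\int^\oplus\HH_z\,d\mu(z)$, with $\mu$ a quasi-invariant probability measure and $\HH_z\ne0$, so that
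\begin{equation}\label{eq:disint}
(\sigma(f)\xi)(z)=\int_G\pi_z(f(g))U(z,g)\xi(g^{-1}z)\Delta(z,g)^{-1/2}\,dg.
\end{equation}
Here $\pi_z$ is a representation of $A$, the unitary $U(z,g)\colon\HH_{g^{-1}z}\to\HH_z$ intertwines $\pi_{g^{-1}z}$ with $\pi_z\circ\alpha_g$, and $\Delta>0$ is determined by
\begin{equation}\label{eq:qi}
\int_Z\int_G\Phi(z,g)\,dg\,d\mu(z)=\int_Z\int_G\Phi(gx,g)\Delta(gx,g)\,\delta_G(g)^{-1}dg\,d\mu(x).
\end{equation}
These data can be chosen to be Borel and to satisfy $U(z,gh)=U(z,g)U(g^{-1}z,h)$, the same identity for $\Delta$, and the intertwining property everywhere on an invariant conull set, see~\cite{Ram} and \cite[Appendix~B]{Zim}.

\section{Limits of induced representations}\label{sec:limits}

\subsection{Restriction to a family of subgroups}
Fix a representation $\sigma$ over $Z$ as in Section~\ref{ssec:over}. The results of this subsection are versions of the main steps in the proofs of the Effros--Hahn conjecture by Sauvageot, Gootman and Rosenberg, and Renault~\cite{Sau,GR,Ren}. We need them for families other than the stabilizers, so we include proofs.

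\begin{lemma}\label{lem:modular}
For every family of subgroups $(S_z)_z$, identity~\eqref{eq:qi} remains true if $G$, $dg$ and $\delta_G$ are replaced by the subgroup attached to the point of $Z$, its Haar measure and its modular function. If $S_z\subset G_z$ for all $z$, then $\Delta(z,\cdot)=\delta_{S_z}$ on $S_z$ for almost all $z$.
\end{lemma}

\begin{proof}
Fix a probability density $b$ on $G$ and a Borel function $\Phi\ge0$. By~\eqref{eq:qi}, the integral $\iint\Phi(z,t)\,d\beta_{S_z}(t)\,d\mu(z)$ equals
$$
\iiint\Phi(gx,gug^{-1})\,b(g)\Delta(gx,g)\,\omega(g,S_x)\,d\beta_{S_x}(u)\,\delta_G(g)^{-1}dg\,d\mu(x).
$$
Substitute $u\mapsto u^{-1}$ and then $g\mapsto gu^{-1}$. The measure $\delta_G(g)^{-1}dg$ is right invariant, and the two factors $\delta_{S_x}(u)^{\pm1}$ cancel by~\eqref{eq:omega}. Now return to the variables $z=gx$ and $t=gug^{-1}$, using $\Delta(t^{-1}z,t^{-1}g)=\Delta(z,t)^{-1}\Delta(z,g)$. We get
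$$
\iiint\Phi(t^{-1}z,t^{-1})\Delta(z,t)^{-1}\,b(t^{-1}g)\,dg\,d\beta_{S_z}(t)\,d\mu(z).
$$
Integrating out $g$ and inverting $t$ gives the first claim. If $S_z$ fixes $z$, this claim says that $\Delta(z,t)=\delta_{S_z}(t)$ almost everywhere, and homomorphisms that agree almost everywhere are equal.
\end{proof}

By the lemma, the analogue of~\eqref{eq:disint},
\begin{equation}\label{eq:sigmaS}
(\sigma_S(\varphi)\xi)(z):=\int_{S_z}\pi_z(\varphi(S_z,t))U(z,t)\xi(t^{-1}z)\Delta(z,t)^{-1/2}\,d\beta_{S_z}(t),
\end{equation}
is the integrated form of a representation of the measured groupoid $\{(z,t):t\in S_z\}$. It therefore defines a representation $\sigma_S$ of $A\rtimes\Sigma$.

Let $(T_z)_z$ be a second family, with $T_z\subset S_z\cap G_z$. Then $\pi_z$ and $U(z,\cdot)$ define a representation $\rho_z$ of $A\rtimes T_z$. Put
$$
\sigma_{S,T}:=\int_Z^\oplus\big(S_z,\Ind_{T_z}^{S_z}\rho_z\big)\,d\mu(z).
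$$
For the constant family $S_z=G$ we regard $\sigma_G=\sigma$ and $\sigma_{G,T}$ as representations of $A\rtimes G$. Recall that the \emph{affinity} of two finite measures $m$ and $m'$ is the number $\int\sqrt{dm\,dm'}$.

\begin{lemma}\label{lem:coefficients}
Let $\xi\in\HH$, and let $m^z=b(z,\cdot)\beta_{S_z}$ be measures of uniformly bounded mass, with $b\ge0$ Borel. For $g\in S_z$, let $\kappa(z,g)$ be the affinity of the images of $m^z$ and $gm^{g^{-1}z}$ in $T_z\backslash S_z$. Then there is a vector $\eta$ such that $\|\eta\|^2=\int m^z(S_z)\|\xi(z)\|^2d\mu(z)$ and
$$
(\sigma_{S,T}(\varphi)\eta,\eta)=\iint\kappa(z,g)\big(\pi_z(\varphi(S_z,g))U(z,g)\xi(g^{-1}z),\xi(z)\big)\Delta(z,g)^{-1/2}\,d\beta_{S_z}(g)\,d\mu(z).
$$
These vectors span a dense subspace of the space of $\sigma_{S,T}$.
\end{lemma}

\begin{proof}
For $x\in Z$, $h\in S_x$ and $z=hx$, put
$$
B(z,h):=\int_{T_x}b(z,ht)\,d\beta_{T_x}(t),\qquad
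\eta_x(h):=\Delta(z,h)^{1/2}B(z,h)^{1/2}U(z,h)^*\xi(z).
$$
A Borel section identifies $S_z$ with $T_z\times(T_z\backslash S_z)$, and $\beta_{S_z}$ with the product of $\beta_{T_z}$ and a $\sigma$-finite measure. As $hT_x=T_zh$, the number $B(z,h)$ is the density of the image of $m^z$ at $T_zh$, up to a positive factor independent of $b$. In particular, $B$ is finite almost everywhere, and
\begin{equation}\label{eq:kappa}
\kappa(z,g)=\int_{S_z}b(z,h)\Big(\frac{B(g^{-1}z,g^{-1}h)}{B(z,h)}\Big)^{1/2}d\beta_{S_z}(h).
\end{equation}

By Lemma~\ref{lem:modular} for the family $T$, for almost all $x$ the function $\eta_x$ has the equivariance required of a vector in $\Ind_{T_x}^{S_x}\rho_x$. By~\eqref{eq:ind} and the cocycle identities, its image under $\varphi$ takes at $h$ the value
$$
\Delta(z,h)^{1/2}U(z,h)^*\int_{S_z}B(g^{-1}z,g^{-1}h)^{1/2}\pi_z(\varphi(S_z,g))U(z,g)\xi(g^{-1}z)\Delta(z,g)^{-1/2}\,d\beta_{S_z}(g).
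$$
To compute scalar products with $\eta_x$ we can take $c=b/B$ on the set where $B>0$. Passing from the variables $(x,h)$ to $(z,h)$ by Lemma~\ref{lem:modular} for the family $S$, and using~\eqref{eq:kappa}, we obtain both formulas.

For the last claim, fix a strictly positive $b$. If $\Phi(z,h)\ge0$ is bounded, Borel and left $T_z$-invariant in $h$, then replacing $b$ by $\Phi^2b$ multiplies $\eta_x(h)$ by $\Phi(hx,h)$. Suppose $\eta'$ is orthogonal to all these vectors. The argument of $(\eta_x(h),\eta'_x(h))$ is constant on the cosets $hT_x$, so this scalar product vanishes almost everywhere. Letting $\xi$ run through a sequence that is total in every fiber, we get $\eta'=0$.
\end{proof}

For a finite signed measure $m$ on $G$ and a closed subgroup $T$, denote by $\|m\|_T$ the total variation of the image of $m$ in $T\backslash G$. This is a Borel function of $(T,m)$, and $\|gm\|_{gTg^{-1}}=\|m\|_T$. It does not increase if we enlarge $T$ or convolve $m$ on the right with a probability measure.

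\begin{defn}\label{def:amenable}
The action $G\curvearrowright Z$ is \emph{amenable modulo} a family $(T_z)_z$ if for every $\eps>0$ and every Borel probability measure $p$ on $G\times Z$ there is a Borel map $z\mapsto m^z\in\Prob(G)$ such that
$$
\int\|gm^z-m^{gz}\|_{T_{gz}}\,dp(g,z)<\eps.
$$
\end{defn}

\begin{prop}\label{prop:EH}
With the above notation, we have:
\begin{enumerate}
\item[(i)] if $T_z=S_z\cap G_z$ for all $z$, then $\sigma_{S,T}\prec\sigma_S$;
\item[(ii)] if $G\curvearrowright Z$ is amenable modulo $(T_z)_z$, then $\sigma\prec\sigma_{G,T}$;
\item[(iii)] if $\sigma$ is irreducible as a representation over $Z$, then for almost all $z$ and almost all components $\rho$ in a decomposition of $\rho_z$ into irreducibles, $\ker\Ind_{T_z}^G\rho=\ker\sigma_{G,T}$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Take $\xi$, $m^z$ and $\eta$ as in Lemma~\ref{lem:coefficients}. The map $h\mapsto h^{-1}z$ defines a Borel embedding $T_z\backslash S_z\to Z$. Let $\bar m^z$ be the image of $m^z$ under this map. Then $\kappa(z,g)$ is the affinity of $\bar m^z$ and $\bar m^{g^{-1}z}$. Choose a refining sequence of finite partitions $\mathcal P_n$ generating the Borel structure of $Z$, and put $a_C(z)=\bar m^z(C)^{1/2}$. By martingale convergence,
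$$
\kappa(z,g)=\lim_n\sum_{C\in\mathcal P_n}a_C(z)a_C(g^{-1}z).
$$
These sums are uniformly bounded, so
$$
(\sigma_{S,T}(\varphi)\eta,\eta)=\lim_n\sum_{C\in\mathcal P_n}(\sigma_S(\varphi)a_C\xi,a_C\xi).
$$
Hence $|(\sigma_{S,T}(\varphi)\eta,\eta)|\le\|\sigma_S(\varphi)\|\,\|\eta\|^2$. It follows that $\sigma_{S,T}(\ker\sigma_S)$ annihilates a total set of vectors.

(ii) Apply Definition~\ref{def:amenable} to a measure $p$ equivalent to $dg\,d\mu$, and convolve the resulting measures on the right with a fixed probability density. We get a sequence of families of absolutely continuous probability measures whose affinities $\kappa_n$ tend to $1$ almost everywhere. For $\xi\in\HH$, Lemma~\ref{lem:coefficients} gives vectors $\eta_n$ of norm $\|\xi\|$ with $(\sigma_{G,T}(f)\eta_n,\eta_n)\to(\sigma(f)\xi,\xi)$ for all $f\in C_c(G;A)$.

(iii) For an ideal $I\subset A\rtimes G$, let $e_z$ be the support projection of $\rho_z(I^\Sigma)$. This is a measurable field of projections. By~\eqref{eq:ISigma}, $1-e_z$ defines the largest subrepresentation of $\rho_z$ whose induced representation vanishes on $I$. Hence the field is equivariant, and by irreducibility it is either $0$ or $1$ almost everywhere. In the first case $\sigma_{G,T}$ and almost all $\Ind_{T_z}^G\rho$ vanish on $I$. In the second case $\sigma_{G,T}(I)\ne0$, and almost all $\rho$ are nondegenerate on $I^\Sigma$, so that $(\Ind_{T_z}^G\rho)(I)\ne0$. It remains to let $I$ run through the ideals given by a countable base of $\Prim(A\rtimes G)$.
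\end{proof}

\subsection{Subgroup spaces and the closure criterion}
We return to a groupoid $\G$ acting on $A$.

\begin{defn}
A \emph{subgroup space} for $\G$ is a locally compact $\G$-space $W$, proper over $\Gu$, with a continuous equivariant map $w\mapsto S_w\in\Sub(\G)$ such that $S_w$ fixes $w$.
\end{defn}

Fix such a space. The pullback $A_W$ of $A$ to $W$ is a $\G$-algebra with fibers $A_x\otimes C(W_x)$. We write elements of $C_c(\G;A_W)$ as functions $f(w,g)\in A_{r(g)}$, where $w\in W_{r(g)}$. By properness we have a nondegenerate homomorphism $A\rtimes\G\to A_W\rtimes\G$. For $\varphi\in C_c(\Sigma;A)$, define $\varphi\cdot f\in C_c(\G;A_W)$ by
$$
(\varphi\cdot f)(w,g):=\int_{S_w}\varphi(S_w,t)\,\alpha_t(f(w,t^{-1}g))\,d\beta_{S_w}(t).
$$
Since $S_w$ fixes $w$, we have $(\varphi\cdot f)*f'=\varphi\cdot(f*f')$.

If $\G$ is a group, a representation $\theta$ of $A_W\rtimes\G$ is the same as a representation over $W$. Formulas~\eqref{eq:disint} and~\eqref{eq:sigmaS} then give
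\begin{equation}\label{eq:multiplier}
\theta(\varphi\cdot f)=\theta_S(\varphi)\theta(f).
\end{equation}
The same computation applies if $\theta$ is realized over a larger space $Z\to W$, with the family $S$ pulled back to $Z$. Since~\eqref{eq:multiplier} determines $\theta_S$, this does not change $\theta_S$.

Let $F\subset\Sub(\G,A)^\wedge$ be a closed invariant set, and put $\|\varphi\|_F=\sup_{(S,\rho)\in F}\|\rho(\varphi)\|$. Call a representation $\sigma$ of $A_W\rtimes\G$ \emph{$F$-bounded} if
$$
\|\sigma(\varphi\cdot f)\|\le\|\varphi\|_F\,\|f\|\quad\text{for all}\quad\varphi\in C_c(\Sigma;A),\ f\in C_c(\G;A_W).
$$
A representation weakly contained in a sum of $F$-bounded representations is again $F$-bounded.

\begin{lemma}\label{lem:bounded}
Let $H\subset\Gxx$ be a closed subgroup and $W'\subset W_x$ a closed $H$-invariant set such that $S_w\subset H$ for all $w\in W'$. Let $\theta$ be a representation of $(A_x\otimes C(W'))\rtimes H$. Then the representation $\Ind_H^\G\theta$ of $A_W\rtimes\G$ is $F$-bounded if and only if the support of $\theta_S$ is contained in $F$.
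\end{lemma}

\begin{proof}
For $f\in C_c(\G;A_W)$ and $h\in\G_x$, define $f_h$ on $W'\times H$ by $f_h(w,t)=\alpha_h^{-1}(f(hw,ht))$. The functions $\eta_{f,v}(h)=\theta(f_h)v$ are the elementary tensors in Rieffel's picture of $\Ind_H^\G\theta$. They form a total set, and $(\Ind_H^\G\theta)(f')\eta_{f,v}=\eta_{f'*f,v}$.

From the definitions, $(\varphi\cdot f)_h=\varphi^h\cdot f_h$. So $\eta_{\varphi\cdot f,v}(h)=\theta_S(\varphi^h)\eta_{f,v}(h)$ by~\eqref{eq:multiplier}. Therefore
$$
(\Ind_H^\G\theta)(\varphi\cdot f)=D(\varphi)(\Ind_H^\G\theta)(f),\quad\text{where}\quad(D(\varphi)\eta)(h)=\theta_S(\varphi^h)\eta(h).
$$
By nondegeneracy, $F$-boundedness means that $\|D(\varphi)\|\le\|\varphi\|_F$ for all $\varphi$. The norm of $D(\varphi)$ is the essential supremum of $\|\theta_S(\varphi^h)\|$. By separability, the condition thus says that $h\theta_S$ is supported in $F$ for almost all $h$. As $F$ is invariant, the lemma follows.
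\end{proof}

We can now prove the general form of our criterion.

\begin{thm}\label{thm:general}
Let $W$ be a subgroup space for $\G$, and let $\Omega\subset\Sub(\G,A)^\wedge$ be a set of pairs whose subgroups are all of the form $S_w$. Let $(P,\tau)$ be a Mackey pair, with $P\in\Prim A_x$, and put $K=\G_P$. Assume that $K\curvearrowright W_x$ is amenable modulo $(S_w\cap K)_w$. Then the following conditions are equivalent:
\begin{enumerate}
\item $\Ind_K^\G\tau$ is weakly contained in the sum of the representations induced by the pairs in $\Omega$;
\item there are a closed subgroup $S\subset\Gxx$ and an irreducible representation $\rho$ of $A_x\rtimes(S\cap K)$ lying over $P$ such that
$$
\big(S,\Ind_{S\cap K}^S\rho\big)\in\overline{\G\Omega}\qquad\text{and}\qquad\tau\prec\Ind_{S\cap K}^K\rho.
$$
\end{enumerate}
\end{thm}

Note that $(P,\rho)$ is a Mackey pair for $S$, so $\Ind_{S\cap K}^S\rho$ is irreducible.

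\begin{proof}
If (2) holds, then $\Ind_K^\G\tau\prec\Ind_S^\G\Ind_{S\cap K}^S\rho$ by (I1), and (1) follows by continuity of induction.

Assume (1), and put $F=\overline{\G\Omega}$ and $G=\Gxx$. We first reduce the problem to the group $G$. For every $(S_w,\rho)\in\Omega$, the representation $\Ind_{S_w}^\G(\rho\otimes\ev_w)$ of $A_W\rtimes\G$ extends $\Ind_{S_w}^\G\rho$. It is $F$-bounded by Lemma~\ref{lem:bounded} with $H=S_w$ and $W'=\{w\}$. Let $C$ be the quotient of $A_W\rtimes\G$ by the common kernel of these representations. By (1), $\Ind_K^\G\tau$ is an irreducible representation of the image of $A\rtimes\G$ in $C$. Extending a pure state, we get an irreducible representation $\tilde\sigma$ of $C$ whose restriction to $A\rtimes\G$ contains $\Ind_K^\G\tau$. It is $F$-bounded.

The projection of the orbit $[x]$ commutes with $\tilde\sigma$ and is nonzero, so it equals $1$. By (I2), we have $\tilde\sigma=\Ind_G^\G\sigma$ for an irreducible representation $\sigma$ of $(A_x\otimes C(W_x))\rtimes G$ whose restriction to $A_x\rtimes G$ contains $\Ind_K^G\tau$. By Lemma~\ref{lem:bounded} with $H=G$ and $W'=W_x$, the support of $\sigma_S$ is contained in $F$.

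Next, consider the measure $E$ on $\Prim A_x$ defined by $\sigma|_{A_x}$ as in Section~\ref{ssec:Mackey}. It is equivariant and commutes with $\sigma(A_x\otimes C(W_x))$. Identify the Borel set $GP$ with $G/K$. On the space of $\Ind_K^G\tau$ the measure $E$ is the canonical system of imprimitivity on $G/K$. Hence $E(GP)\ne0$, and $E(GP)=1$ by irreducibility. Thus $\sigma$ is an irreducible representation over
$$
Z:=G/K\times W_x,
$$
both for the algebra $A_x$ and for $A':=A_x\otimes C_0(G/K)$. As a representation of $A'\rtimes G$ it contains $\Ind_K^G(\tau\otimes\ev_{eK})$. For almost all $z=(aK,w)$, the representation of $A_x$ on $\HH_z$ lies over $aP$, and $C_0(G/K)$ acts there by $\ev_{aK}$. Put
$$
S_z:=S_w,\qquad T_z:=S_z\cap G_z=S_w\cap aKa^{-1}.
$$

The action $G\curvearrowright Z$ is amenable modulo $(T_z)_z$. Indeed, let $\gamma\colon G/K\to G$ be a Borel section. Given a Borel map $m_0\colon W_x\to\Prob(K)$, put $m^{(o,w)}=\gamma(o)m_0^{w'}$, where $w'=\gamma(o)^{-1}w$. Then, for $z=(o,w)$ and $k=\gamma(go)^{-1}g\gamma(o)\in K$,
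$$
\|gm^z-m^{gz}\|_{T_{gz}}=\|km_0^{w'}-m_0^{kw'}\|_{S_{kw'}\cap K}.
$$
So it suffices to apply our assumption to the image of a given measure $p$ under $(g,z)\mapsto(k,w')$.

Now apply Proposition~\ref{prop:EH}(i) to $A_x$, and parts (ii) and (iii) to $A'$. For almost all $z=(aK,w)$ and almost all irreducible components $\rho$ of $\rho_z$, we find that $\rho$ lies over $aP$,
$$
\big(S_w,\Ind_{T_z}^{S_w}\rho\big)\in F\qquad\text{and}\qquad
\Ind_K^G(\tau\otimes\ev_{eK})\prec\Ind_{T_z}^G(\rho\otimes\ev_{aK}).
$$
Choose one such pair $(z,\rho)$. After conjugating by $a^{-1}$ we may assume that $a=e$. Then $T_z=S_w\cap K$, and $\tau\prec\Ind_{T_z}^K\rho$ by (I1) and (I3). This proves (2).
\end{proof}

\section{Lie groupoids}\label{sec:Lie}

\subsection{Algebraic actions}
By a \emph{$p$-adic algebraic group} we mean the group of $\F$-points of a linear algebraic group over a finite extension $\F$ of $\mathbb Q_p$. When dealing with Lie groups we put $\F=\R$. Call a group $K$ \emph{admissible} if it is either a Lie group with amenable component group $K/K^\circ$ or a $p$-adic algebraic group.

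An \emph{algebraic $K$-space} is a closed invariant subset $Y$ of the set of $\F$-points of an $\F$-variety with an action of a linear algebraic $\F$-group $\mathbf H$, where $K$ acts through a continuous homomorphism $\phi\colon K\to\mathbf H(\F)$. In the $p$-adic case we require $\phi$ to be algebraic.

For a Lie group or a $p$-adic algebraic group $M$, let $M^+$ be the closed normal subgroup generated by the elements $\exp e$, where $(e,h,f)$ runs through the $\mathfrak{sl}_2$-triples in $\Lie M$. If $M$ is admissible, then $M/M^+$ is amenable. Indeed, in the real case $M^+$ contains the noncompact simple factors of a Levi subgroup. In the $p$-adic case it contains all unipotent elements of a semisimple Levi subgroup. These generate a cocompact subgroup of it \cite[Section~I.2.3]{Mar}, so $M/M^+$ is solvable-by-compact.

\begin{prop}\label{prop:amenable}
Let $K$ be an admissible group and $Y$ an algebraic $K$-space.
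\begin{enumerate}
\item[(i)] The stabilizers $K_y$ are admissible.
\item[(ii)] Let $Z$ be a standard Borel $K$-space with a family of subgroups $(T_z)_z$. Assume there is an equivariant Borel map $z\mapsto\nu_z\in\Prob(Y)$ such that $K_y^+\subset T_z$ for all $z$ and $\nu_z$-almost all~$y$. Then $K\curvearrowright Z$ is amenable modulo $(T_z)_z$.
\end{enumerate}
\end{prop}

\begin{proof}
We first find a closed normal subgroup $K_1\subset K$ with amenable quotient such that the $K_1$-orbits in $Y$ are locally closed and the stabilizers $M_y:=(K_1)_y$ are admissible. Orbits of algebraic groups over $\F$ are locally closed \cite[Section~3.1]{Zim}, so in the $p$-adic case we take $K_1=K$, and (i) is clear.

In the real case, replace $\phi$ by $\phi\times\mathrm{Ad}$. Then $K^\circ\cap\ker\phi$ is abelian, so $\ker\phi$ is amenable as a discrete group. Let $\fk_1$ be the last term of the derived series of $\Lie K$. The Lie algebra $d\phi(\fk_1)$ is perfect, hence algebraic \cite[Corollary~7.9]{Bor}. So the corresponding connected group $H_1$ is the identity component of a real algebraic group. Put $K_1=\phi^{-1}(H_1)$. Its orbits are those of $H_1$, and they are locally closed. The group $M_y$ is an extension by $\ker\phi$ of a group with finitely many components, so it is admissible. The group $K/K_1$ has solvable identity component and amenable component group, so it is amenable even as a discrete group. Since $K_y/M_y$ embeds into it, we also get (i).

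Put $L_y=M_y^+\subset K_y^+$. This is a family of subgroups for $K$. It is Borel, because for every open set $O\subset K$ the set $\{y:L_y\cap O\ne\emptyset\}$ is a countable union of projections of locally closed subsets of spaces $Y\times(\Lie K)^{3j}$, hence is $\sigma$-compact.

Fix an exhaustion of $K$ by compact sets $C_n$ and a sequence $(\psi_j)_j$ dense in $C_c(K)_+$ for the inductive limit topology. Let $u_n^y$ be the first of the normalized nonzero measures $\psi_j\beta_{M_y}$ such that
$$
\int_{M_y\cap C_n}\|au_n^y-u_n^y\|_{L_y}\,d\beta_{M_y}(a)<2^{-n}.
$$
It exists by Reiter's property for $M_y/L_y$, and it is Borel in $y$. The elements $a\in M_y$ with $\|au_n^y-u_n^y\|_{L_y}\to0$ form a conull subgroup, hence all of $M_y$.

Since the $K_1$-orbits are locally closed, there is a Borel map $\gamma\colon Y\to K_1$ such that $\bar y:=\gamma(y)^{-1}y$ depends only on the orbit $K_1y$. Put $m_n^y=\gamma(y)u_n^{\bar y}$. For $a\in K_1$ we have $\gamma(ay)^{-1}a\gamma(y)\in M_{\bar y}$, and therefore
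\begin{equation}\label{eq:K1}
\|am_n^y-m_n^{ay}\|_{L_{ay}}\to0\quad(a\in K_1,\ y\in Y).
\end{equation}

Finally, for $v\in\Prob(K)$ and $z\in Z$, define $\tilde m_n^z=\iint km_n^{k^{-1}y}\,dv(k)\,d\nu_z(y)$. Then
$$
g\tilde m_n^z-\tilde m_n^{gz}=\iint km_n^{k^{-1}y}\,d(gv-v)(k)\,d\nu_{gz}(y)\quad(g\in K).
$$
Replace $k$ in the integrand by the representative of $kK_1$ given by a Borel section. By~\eqref{eq:K1} and dominated convergence, the error tends to zero in $\|\cdot\|_{T_{gz}}$. Hence
$$
\limsup_n\|g\tilde m_n^z-\tilde m_n^{gz}\|_{T_{gz}}\le\|g\bar v-\bar v\|,
$$
where $\bar v$ is the image of $v$ in $K/K_1$. Given $p$ and $\eps$, amenability of $K/K_1$ provides $v$ with $\int\|g\bar v-\bar v\|\,dp<\eps$. By Fatou's lemma, $\tilde m_n$ then satisfies Definition~\ref{def:amenable} for large $n$.
\end{proof}

\subsection{Blowing up the anchor}\label{ssec:blowup}
Let $\G$ be a Lie groupoid over $X=\Gu$, with Lie algebroid $\fA$ and anchor $\an\colon\fA\to TX$. A local bisection through $g\in\G$ defines isomorphisms $\fA_{s(g)}\to\fA_{r(g)}$ and $T_{s(g)}X\to T_{r(g)}X$ intertwining the anchors. They depend only on $g$ and the tangent space $\Lambda\subset T_g\G$ of the bisection, and they are continuous in $(g,\Lambda)$. The induced maps on the kernel and cokernel of $\an$ depend only on $g$, see~\cite{ELW}.

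In particular, $K=\Gxx$ acts linearly on its Lie algebra $\fk=\ker\an_x$ and on $\NN=T_xX/\an_x(\fA_x)$. Up to a common sign, the differentials of these actions are
\begin{equation}\label{eq:actions}
\xi\cdot\eta=[\xi,\eta](x),\qquad\xi\cdot v=[\an\xi,v](x),
\end{equation}
where $\xi$, $\eta$ and $v$ are extended arbitrarily to local sections.

For a point $x$ where $\an_x$ has rank $m$, put
$$
\iota(x):=\big(\ker\an_x,[\wedge^1\an_x],\dots,[\wedge^m\an_x]\big)\in\Gr(\fA_x)\times\prod_{j=1}^m\mathbb P\Hom(\wedge^j\fA_x,\wedge^jT_xX).
$$
For each $m$ the spaces on the right form a bundle over $X$ with compact fibers. Let $Y$ be the closure of $\iota(X)$ in the disjoint union of these finitely many bundles. It is proper over $X$. We write its points as $y=(\fs(y),y_1,\dots,y_m)$. Such limits of exterior powers are the classical complete collineations, see~\cite{Tha}.

The groupoid acts on $Y$. Indeed, the isomorphisms defined by $(g,\Lambda)$ map $\iota(s(g))$ to $\iota(r(g))$. If $y=\lim\iota(x_n)$ lies over $s(g)$, choose $g_n\to g$ with $s(g_n)=x_n$. Then $(g,\Lambda)y=\lim\iota(r(g_n))$. This point lies in $Y$ and does not depend on $\Lambda$, and we denote it by $gy$. Since locally $\Lambda$ can be chosen continuously in $g$, the map $(g,y)\mapsto gy$ is continuous. The axioms of an action follow by continuity.

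The next lemma is the place where smoothness is used.

\begin{lemma}\label{lem:key}
Let $x\in X$ and $K=\Gxx$. Then $Y_x$ is an algebraic $K$-space, and for $y\in Y_x$ every perfect subalgebra of $\Lie K_y$ is contained in $\fs(y)$.
\end{lemma}

\begin{proof}
Let $y=\lim\iota(x_n)$, with $\an_{x_n}$ of rank $m$. Choose coordinates and a trivialization of $\fA$ near $x$. Consider singular value decompositions
$$
\an_{x_n}=\sum_{i=1}^m\lambda_{i,n}\,e_{i,n}^*\otimes f_{i,n},\qquad|\lambda_{1,n}|\ge\dots\ge|\lambda_{m,n}|>0,
$$
where $(e_{i,n})_i$ and $(f_{i,n})_i$ are orthonormal bases. Passing to a subsequence, we may assume that these bases converge to $(e_i)_i$ and $(f_i)_i$, and that the ratios $\lambda_{j,n}/\lambda_{i,n}$ converge for $j\ge i$.

Call $q\in\{0,\dots,m\}$ a \emph{gap} if $q=0$, $q=m$ or $\lambda_{q+1,n}/\lambda_{q,n}\to0$. For a gap $q$, put
$$
U_q=\operatorname{span}\{e_i:i>q\},\quad V_q=\operatorname{span}\{f_i:i\le q\},\quad
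d_q=(e_1^*\wedge\dots\wedge e_q^*)\otimes(f_1\wedge\dots\wedge f_q).
$$
The rank $q_0$ of $\an_x$ is a gap, with $U_{q_0}=\fk$ and $V_{q_0}=\an_x(\fA_x)$. We also have $U_m=\fs(y)$.

Let $j\ge q$ and divide $\wedge^j\an_{x_n}$ by $\lambda_{1,n}\cdots\lambda_{j,n}$. Only terms involving all the indices $1,\dots,q$ survive in the limit. So $y_j$ is a line in the subspace
$$
d_q\wedge\Hom\big(\wedge^{j-q}U_q,\wedge^{j-q}(T_xX/V_q)\big).
$$
For $j\le q_0$ we simply have $y_j=[\wedge^j\an_x]$. Taking $q=q_0$, we see that the compact space $Y_x$ embeds equivariantly into a finite union of products of $\Gr(\fk)$ and the spaces $\mathbb P\Hom(\wedge^i\fk,\wedge^i\NN)$. This proves the first claim.

Let $\fl\subset\Lie K_y$ be perfect. We have $\fl\subset U_{q_0}$. It suffices to show that if $q_0\le q<q'$ are consecutive gaps and $\fl\subset U_q$, then $\fl\subset U_{q'}$. Put $\lambda_n=\lambda_{q+1,n}$ and
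$$
c:=\sum_{q<i\le q'}\Big(\lim_n\frac{\lambda_{i,n}}{\lambda_n}\Big)e_i^*\otimes f_i\colon\ U_q\to T_xX/V_q.
$$
The kernel of $c$ is $U_{q'}$. We have $y_q=[d_q]$ (if $q>0$) and $y_{q+1}=[d_q\wedge c]$. Hence $K_y$ preserves $U_q\subset\fk$, the image of $V_q$ in $\NN$, and the line spanned by $c$. A perfect Lie algebra acts trivially on a line, so
\begin{equation}\label{eq:equivariant}
c([\xi,\eta])=\xi\cdot c(\eta)\quad(\xi,\eta\in\fl).
\end{equation}

We next show that $c$ is a cocycle. The decomposition of $\an_{x_n}$ shows the following: if $\zeta_n\in\fA_{x_n}$ converge to $\zeta\in U_q$ and the vectors $\an_{x_n}(\zeta_n)/\lambda_n$ converge, then their limit equals $c(\zeta)$ modulo $V_q$. Given $\xi,\eta\in\fl$, choose $\xi_n\to\xi$ and $\eta_n\to\eta$ in $\operatorname{span}\{e_{i,n}:i>q\}$. Then $\an_{x_n}(\xi_n)/\lambda_n$ and $\an_{x_n}(\eta_n)/\lambda_n$ converge to representatives of $c(\xi)$ and $c(\eta)$. View $\xi_n$ and $\eta_n$ as constant sections of $\fA$. Since the anchor preserves brackets,
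$$
\an_{x_n}\big([\xi_n,\eta_n](x_n)\big)=D_{x_n}(\an\eta_n)\,\an_{x_n}(\xi_n)-D_{x_n}(\an\xi_n)\,\an_{x_n}(\eta_n),
$$
where $D$ denotes the derivative of a vector field in our coordinates. Divide by $\lambda_n$ and let $n\to\infty$. We have $[\xi_n,\eta_n](x_n)\to[\xi,\eta]\in\fl$, and $-D_x(\an\xi)v=\xi\cdot v$ by~\eqref{eq:actions}. Therefore
$$
c([\xi,\eta])=\xi\cdot c(\eta)-\eta\cdot c(\xi).
$$
By~\eqref{eq:equivariant}, the right hand side equals $2c([\xi,\eta])$. Thus $c$ vanishes on $[\fl,\fl]=\fl$, that is, $\fl\subset U_{q'}$.
\end{proof}

\begin{remark}\label{rem:action}
For a smooth action of a Lie group $G$ on a manifold $V$, the anchor at $v$ is the infinitesimal action $\fg\to T_vV$, and $G$ acts on $Y$ through its actions on $\fg$ and $TV$. In this form the construction and the lemma also hold for a $p$-adic algebraic group acting on the $\F$-points of a smooth variety. The only change in the proof is that the singular value decomposition is replaced by the Smith normal form, and orthonormal bases by bases of fixed lattices over the ring of integers.
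\end{remark}

\subsection{Main results}
We view $(x,\tau)\in\Stab(\G)^\wedge$ as the subgroup--representation pair $(\Gxx,\tau)$, and write $\Ind(x,\tau)$ for the kernel of $\Ind_{\Gxx}^\G\tau$.

\begin{thm}\label{thm:Lie}
Let $\G$ be a Lie groupoid, $\Omega\subset\Stab(\G)^\wedge$ and $(x,\tau)\in\Stab(\G)^\wedge$. Assume that the component group of $\Gxx$ is amenable. Then $\Ind(x,\tau)$ lies in the closure of $\Ind\Omega$ in $\Prim C^*(\G)$ if and only if the closure of $\G\Omega$ in Fell's space of pairs contains a pair $(S,\rho)$ such that
$$
S\subset\Gxx\qquad\text{and}\qquad\tau\prec\Ind_S^{\Gxx}\rho.
$$
\end{thm}

\begin{proof}
Let $W$ be the closure of $\{(\iota(x'),\G_{x'}^{x'}):x'\in X\}$ in $Y\times_X\Sub(\G)$. It is invariant and proper over $X$. If $(y,S)\in W$, then $S$ fixes $y$ by continuity. So $W$ is a subgroup space, and every isotropy group occurs in it.

Put $K=\Gxx$ and take $(y,S)\in W_x$, say, $(y,S)=\lim(\iota(x_n),\G_{x_n}^{x_n})$. Every $\xi\in\fs(y)$ is a limit of vectors $\xi_n\in\ker\an_{x_n}$. Extend $\xi_n$ and $\xi$ to constant local sections of $\fA$, and then to right invariant vector fields. Their integral curves through $x_n$ and $x$ are the one-parameter subgroups $\exp(t\xi_n)$ and $\exp(t\xi)$. By continuous dependence of integral curves on parameters, $\exp\xi=\lim\exp\xi_n\in S$.

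By Lemma~\ref{lem:key} we conclude that $K_y^+\subset S$. Proposition~\ref{prop:amenable}(ii), with $\nu_{(y,S)}$ the point mass at $y$, shows that $K\curvearrowright W_x$ is amenable modulo the groups $S$. It remains to apply Theorem~\ref{thm:general} to $A=C_0(X)$.
\end{proof}

\begin{cor}\label{cor:nuclear}
Let $\G$ be a Lie groupoid such that $C^*(\G)$ is nuclear, for example, of type~I. Then $\Ind\colon\Stab(\G)^\wedge\to\Prim C^*(\G)$ is surjective, and \eqref{eq:star} holds for all $(x,\tau)$ and $\Omega$. Hence the ideals of $C^*(\G)$ correspond bijectively to the sets $\Omega\subset\Stab(\G)^\wedge$ that contain every $(x,\tau)$ satisfying the right hand side of~\eqref{eq:star}.
\end{cor}

\begin{proof}
Every representation of $C^*(\G)$ generates an injective von Neumann algebra, and so has injective commutant. Let $K=\Gxx$ and induce the regular representation of $K/K^\circ$. By (I2), the commutant is the group von Neumann algebra of $K/K^\circ$. Hence this discrete group is amenable, and Theorem~\ref{thm:Lie} applies at every point.

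Similarly, let $\mu$ be a quasi-invariant measure on $\Gu$ and $\mathcal R$ the orbit equivalence relation. The regular representation of $(\mathcal R,\mu)$ pulls back to a representation of $\G$ with the same commutant. So the von Neumann algebra of the principal measured groupoid $(\mathcal R,\mu)$ is injective, which implies that $(\mathcal R,\mu)$ is amenable \cite[Section~6.2]{ADR}. By \cite[Theorem~2.1 and Remark~2.2]{IW1}, amenability of $(\mathcal R,\mu)$ for all $\mu$ implies that $\Ind$ is surjective.
\end{proof}

\begin{remark}\label{rem:counter}
Smoothness cannot be dropped, as a variation on the examples of Higson, Lafforgue and Skandalis~\cite{HLS} shows. Let $G=\SL_2(\R)$, and let $(\Gamma_n)_n$ be a decreasing sequence of finite index normal subgroups of a cocompact lattice, with trivial intersection. Let $X$ be the one-point compactification of $\bigsqcup_nG/\Gamma_n$. Take $\G=G\ltimes X$ and $\Omega=\{(e\Gamma_n,1):n\ge1\}$.

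The states defined by the constant functions in $L^2(G/\Gamma_n)$ converge to the character $(\infty,1)$, so $\Ind(\infty,1)\in\overline{\Ind\Omega}$. On the other hand, by cocompactness all conjugates of $\Gamma_n$ converge to $\{e\}$. So the only limit pair at $\infty$ is $(\{e\},1)$, and $1\not\prec\Ind_{\{e\}}^G1$. Thus \eqref{eq:star} fails.

The same argument applies to the quotient of $\G$ by the isotropy groups of the points $x\ne\infty$. Its C$^*$-algebra is an extension of $C^*(G)$ by a direct sum of algebras of compact operators, hence is of type~I. We do not know whether the assumption on the component group in Theorem~\ref{thm:Lie} is necessary.
\end{remark}

\section{Lie groups and algebraic groups}\label{sec:groups}

\subsection{Crossed products}
Let $G$ be a Lie group or a $p$-adic algebraic group. By an admissible subgroup we mean a closed subgroup with amenable component group in the first case, and the group of $\F$-points of an algebraic $\F$-subgroup in the second. An action of $G$ on a C$^*$-algebra provides no manifold to blow up, so we use the flag manifolds of $\fg=\Lie G$ instead.

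\begin{thm}\label{thm:crossed}
Let $G$ be a Lie group or a $p$-adic algebraic group acting on a separable C$^*$-algebra~$A$. Let $\Omega\subset\Sub(G,A)^\wedge$ be a set of pairs with admissible subgroups, and let $(P,\tau)$ be a Mackey pair with admissible stabilizer $G_P$. Then $\Ind_{G_P}^G\tau$ is weakly contained in the sum of the representations induced by the pairs in $\Omega$ if and only if there are a closed subgroup $S\subset G$ and an irreducible representation $\rho$ of $A\rtimes S_P$ lying over $P$ such that
$$
\big(S,\Ind_{S_P}^S\rho\big)\in\overline{G\Omega}\qquad\text{and}\qquad\tau\prec\Ind_{S_P}^{G_P}\rho.
$$
\end{thm}

\begin{proof}
Let $V$ be the disjoint union of all partial flag manifolds of the vector space $\fg$. Apply Section~\ref{ssec:blowup} and Remark~\ref{rem:action} to the adjoint action of $G$ on each of them. We get a compact $G$-space $Y$ and an equivariant Borel map $\iota\colon V\to Y$. The ambient variety of $Y$ carries an algebraic action of $\GL(\fg)$, so $Y$ is an algebraic $G_P$-space.

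Let $H\subset G$ be admissible, with Lie algebra $\fh$, and let $\fn(\fh)$ be the normalizer of $\fh$ in $\fg$. Denote by $V_H\subset V$ the compact set of flags
$$
\fh=F_0\subset F_1\subset\dots\subset F_q=\fn(\fh),\qquad\dim F_i/F_{i-1}=1.
$$
For $v\in V_H$ we have $\fh\subset\Lie G_v\subset\fn(\fh)$. The subalgebra $(\Lie G_v)/\fh$ is triangular in the adjoint representation of $\fn(\fh)/\fh$, so it is solvable. The group $H$ acts on $V_H$, and its identity component (in the $p$-adic case, for the Zariski topology) acts trivially. Since the component group is amenable, there is an $H$-invariant probability measure $\nu$ on $Y$ concentrated on $\iota(V_H)$.

Let $W$ be the closure in $\Sub(G)\times\Prob(Y)$ of the set of all such pairs $(H,\nu)$. It is a subgroup space for $G$ in which every admissible subgroup occurs. We claim that
\begin{equation}\label{eq:plus}
G_y^+\subset S\quad\text{for all}\quad(S,\nu)\in W,\ y\in\operatorname{supp}\nu.
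\end{equation}
Indeed, there are admissible subgroups $H_n\to S$ and flags $v_n\in V_{H_n}$ with $\iota(v_n)\to y$. Then $\Lie G_{v_n}\to\fs(y)$, and the algebras $\fh_n=\Lie H_n$ converge to some $\fh$. The $d$-th derived algebra of $\Lie G_{v_n}$, where $d=\dim\fg$, lies in $\fh_n$. Hence the $d$-th derived algebra of $\fs(y)$ lies in $\fh$. By Lemma~\ref{lem:key}, every $\mathfrak{sl}_2$-triple $(e,h,f)$ in $\Lie G_y$ is therefore contained in $\fh$.

Write $e=\lim e_n$ with $e_n\in\fh_n$. In the real case we get $\exp e=\lim\exp e_n\in S$. In the $p$-adic case $e$ is a nilpotent matrix, so in a suitable basis its norm is as small as we like. Then the exponential series converges uniformly near $e$. For large $n$, the power series $\exp(te_n)$ converges for $|t|\le1$ and satisfies the equations of $H_n$ for small $t$, hence also for $t=1$. So again $\exp e\in S$. This proves~\eqref{eq:plus}.

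For $K=G_P$ we conclude that $K_y^+\subset S\cap K$ for all $(S,\nu)\in W$ and $y\in\operatorname{supp}\nu$. By Proposition~\ref{prop:amenable}(ii), the action $K\curvearrowright W$ is amenable modulo the groups $S\cap K$. Now Theorem~\ref{thm:general} applies.
\end{proof}

Remark~\ref{rem:counter} shows that the assumption on the subgroups in $\Omega$ cannot be omitted. For $A=\mathbb C$ and admissible $G$ the theorem is a converse to Fell's continuity theorem: every irreducible representation that is a limit of representations induced from admissible subgroups is weakly contained in a representation induced by a single limit of conjugates of the inducing pairs.

\subsection{Unitary duals}
Let $N\subset G$ be a closed normal subgroup of type~I. By a Mackey pair for $(G,N)$ we mean a pair $(\chi,\tau)$, where $\chi\in\widehat N$ and $\tau$ is an irreducible unitary representation of $G_\chi$ whose restriction to $N$ is a multiple of $\chi$. We identify it with the point $(G_\chi,\tau)$ of Fell's space of pairs for $G$, and put $\Ind(\chi,\tau)=\ker\Ind_{G_\chi}^G\tau$.

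\begin{thm}\label{thm:dual}
Assume that either
\begin{enumerate}
\item[(a)] $G$ is a Lie group with amenable component group and $N$ is a closed connected nilpotent normal subgroup, or
\item[(b)] $G$ is a $p$-adic algebraic group and $N$ is a normal unipotent algebraic subgroup.
\end{enumerate}
Then every primitive ideal of $C^*(G)$ has the form $\Ind(\chi,\tau)$. For a set $\Omega$ of Mackey pairs, $\Ind(\chi,\tau)$ lies in the closure of $\Ind\Omega$ if and only if there are a closed subgroup $S\supset N$ and a Mackey pair $(\chi,\rho)$ for $(S,N)$ such that
$$
\big(S,\Ind_{S_\chi}^S\rho\big)\in\overline{G\Omega}\qquad\text{and}\qquad\tau\prec\Ind_{S_\chi}^{G_\chi}\rho.
$$
\end{thm}

Case (a) includes all connected Lie groups, whether or not they are of type~I, and all real and complex linear algebraic groups. The new part of the theorem is the description of closures. For algebraic groups the first assertion is classical Mackey theory.

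\begin{proof}
Let $G$ act on $A=C^*(N)$ by conjugation. For $S\supset N$, the map $\rho\mapsto(\rho|_N,\rho)$ identifies $C^*(S)$ with a quotient of $A\rtimes S$. Together these quotient maps give a surjection of $A\rtimes\Sigma$ onto the restriction of $C^*(\Sigma)$ to the closed set $\{S:S\supset N\}$. So the pairs $(S,\rho)$ for $G$ with $S\supset N$ form a closed subspace of $\Sub(G,A)^\wedge$. In a representation induced from $\rho$, where the inducing subgroup contains $N$, an element $n\in N$ acts by $(n\eta)(h)=\rho(h^{-1}nh)\eta(h)$. Hence the induced representation factors through the group C$^*$-algebra if and only if $\rho$ does.

By the orbit method~\cite{Kir,Moo}, there is an equivariant Borel surjection $f\mapsto\chi_f$ from a closed invariant subset $Y\subset(\Lie N)^*$ onto $\widehat N$ whose fibers are the coadjoint $N$-orbits. Thus $G_{\chi_f}=G_fN$. This group is admissible. In case (a) this follows from Proposition~\ref{prop:amenable}(i), since $N$ is connected. In case (b), $G_fN$ is the group of $\F$-points of the product of the corresponding algebraic groups, since their intersection is unipotent and so has trivial first Galois cohomology. The description of closures now follows from Theorem~\ref{thm:crossed}.

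It remains to prove surjectivity. By Proposition~\ref{prop:amenable}(ii), the action $G\curvearrowright Y$ is amenable modulo the groups $G_fN$. Choose a Borel section $\chi\mapsto f(\chi)$ and a Borel map $n=n(g,\chi)\in N$ with $ngf(\chi)=f(g\chi)$. As $N\subset G_{g\chi}$, for every Borel map $m\colon Y\to\Prob(G)$ we have
$$
\|gm^{f(\chi)}-m^{f(g\chi)}\|_{G_{g\chi}}=\|ng\,m^{f(\chi)}-m^{ngf(\chi)}\|_{G_{g\chi}}.
$$
It follows that $G\curvearrowright\widehat N$ is amenable modulo its stabilizers.

An irreducible representation $\sigma$ of $G$ is a representation over $\widehat N=\Prim A$, by Section~\ref{ssec:Mackey}. Apply Proposition~\ref{prop:EH} with $S_\chi=G$ and $T_\chi=G_\chi$. We get $\ker\sigma=\ker\sigma_{G,T}=\ker\Ind_{G_\chi}^G\tau$ in $A\rtimes G$, for some $\chi$ and an irreducible representation $\tau$ of $A\rtimes G_\chi$ lying over $\chi$. By the first paragraph, $(\chi,\tau)$ is a Mackey pair for $(G,N)$.
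\end{proof}

\begin{example}
The C$^*$-algebra of $\R^2\rtimes\SL_2(\R)$ is that of the Lie groupoid $\SL_2(\R)\ltimes\R^2$. The stabilizer $U_v$ of $v\ne0$ consists of the maps $u_v(b)\colon w\mapsto w+b\det(v,w)v$, $b\in\R$. Put $\psi_t^v(u_v(b))=e^{itb}$. The dual consists of $\widehat{\SL_2(\R)}$ and the representations $\pi_t$, $t\in\R$, induced by the pairs $(v,\psi_t^v)$.

Let $\Theta\subset\R$. Since $\psi_t^{av}=\psi^v_{t/a^2}$, the limit pairs at the origin of the set $\{\pi_t:t\in\Theta\}$ are the pairs $(U_v,\psi_s^v)$, where $\|v\|=1$ and $s=\lim t_n/a_n^2$ with $t_n\in\Theta$ and $a_n\to0$. There are none if $0\notin\overline\Theta$. Otherwise $s=0$ occurs, and the positive (negative) values of $s$ occur exactly when $\Theta$ accumulates at $0$ from the right (left).

The representation of $\SL_2(\R)$ induced by $\psi_0^v$ is the integral of the unitary principal series. For $s\ne0$, the one induced by $\psi_s^v$ is tempered and contains exactly one of the two families of discrete series, holomorphic or antiholomorphic, according to the sign of $s$, see \cite[Chapter~15]{Wal}. By Theorem~\ref{thm:Lie}, if $0\in\overline\Theta$, then the closure of $\{\pi_t:t\in\Theta\}$ meets $\widehat{\SL_2(\R)}$ in the irreducible constituents of the unitary principal series, together with one family of discrete series for each side from which $\Theta$ accumulates at $0$.
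\end{example}

\end{document}
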